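\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{ex}[dfn]{Example}

\def\proof{\par\medskip\noindent{\it Proof: }}
\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\Z{{\mathbb Z}}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\D{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{3-manifolds which admit metrics\\ without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
Leeb's existence theorem for metrics of nonpositive curvature fails for closed
graph-manifolds. We determine how far it extends if one asks only for a metric
without conjugate points. The answer depends on the least eigenvalue $\la$ of a
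matrix of gluing invariants: such a metric exists if $\la<0$ and does not exist
if $\la>0$. We also settle the case $\la=0$, except for manifolds finitely
covered by the mapping torus of a multitwist whose twists all have the same
direction. Apart from these, a closed 3-manifold admits a metric without
conjugate points if and only if it is flat, or it is aspherical and its
fundamental group contains a closed hyperbolic surface group.

\section{Introduction}

A closed Riemannian manifold has {\em no conjugate points} if any two points of
its universal cover are joined by exactly one geodesic. Nonpositive curvature
implies this property, and the property implies that the manifold is aspherical.
In dimension 2 the three conditions single out the same closed manifolds.

In dimension 3 the nonpositively curved manifolds are known. By the
Geometrisation Theorem \cite{MT}, a closed aspherical 3-manifold is either
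geometric or splits along tori and Klein bottles into hyperbolic and Seifert
components. Leeb \cite[Theorem 3.3]{Leeb} proved that a single hyperbolic
component guarantees a metric of nonpositive curvature. The remaining
non-geometric manifolds are the {\em graph-manifolds}. Leeb showed that some of
them carry no such metric, and Buyalo and Svetlov \cite{BS}, continuing work of
Buyalo and Kobel'skii, gave a complete criterion.

The existence theorem can therefore be carried further only by relaxing the
curvature condition. Ivanov and Kapovitch \cite[Theorem 7.1]{IK} showed that no
new 3-manifolds appear if one merely excludes focal points, and they asked
whether the same holds for conjugate points. A recent preprint of OpenAI
\cite{OpenAI} gives a counterexample. It constructs a metric without conjugate
points on one particular graph-manifold, glued from two copies of the product of
a one-holed torus and a circle, which has no metric of nonpositive curvature.
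This leads to the

\medskip\noindent
{\bf Question:}
{\em Exactly which closed 3-manifolds carry a Riemannian metric without
conjugate points?}

\medskip\noindent
Only graph-manifolds are in doubt. After passing to a finite cover, their
Seifert components $X_v$ are products. Each decomposing torus $T$ then has an
integer $b_T\neq0$, the intersection number of the two Seifert fibers, and each
component has a rational {\em charge} $k_v$, its Euler number relative to the
neighbouring fibers. Let $\la$ be the least eigenvalue of the symmetric matrix
$A$ given by
\begin{equation}
\label{matrix}
 (Aa)_v=|k_v|\,a_v-\sum_{T\subset\D X_v}\frac{a_{w(T)}}{|b_T|},
\end{equation}
where $X_{w(T)}$ is the component on the other side of $T$. The sign of $\la$
does not depend on the cover. Our main result is:

\medskip\noindent
{\bf Theorem \ref{existence}}
{\em A closed graph-manifold with $\la<0$ admits a smooth Riemannian metric
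without conjugate points. This applies in particular if at least one Seifert
component has charge zero.}

\medskip\noindent
So a component of charge zero plays the role which a hyperbolic component has in
Leeb's theorem. Call a graph-manifold {\em exceptional} if $\la=0$ and all
charges have the same sign. In the other direction we prove:

\medskip\noindent
{\bf Theorem \ref{obstruction}}
{\em If a closed graph-manifold admits a smooth metric without conjugate points,
then $\la<0$ or the manifold is exceptional.}

\medskip\noindent
The matrix $-A$ occurs in Neumann's work on immersed surfaces \cite{Neumann}.
His criterion allows us to state the outcome in terms of the fundamental group:

\medskip\noindent
{\bf Theorem \ref{classification}}
{\em Let $M$ be a closed 3-manifold which is not an exceptional graph-manifold.
Then $M$ admits a metric without conjugate points if and only if $M$ admits a
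flat metric, or $M$ is aspherical and $\pi_1(M)$ contains the fundamental group
of a closed orientable surface of genus $\geq2$.}

\medskip\noindent
We do {\em not} decide the exceptional case. The manifolds concerned are finitely
covered by mapping tori of products of disjoint Dehn twists which all have the
same direction (Lemma \ref{exceptional}). If both directions occur, the mapping
torus does admit a metric without conjugate points (Example \ref{twists}).
Leeb's non-existence result can be strengthened as well:

\medskip\noindent
{\bf Example \ref{chains}}
{\em The graph-manifolds constructed for \cite[Example 4.2]{Leeb} admit no metric
without conjugate points. There are also closed graph-manifolds with arbitrarily
many components which admit a metric without conjugate points but none of
nonpositive curvature.}

\medskip
Our construction shares its framework with \cite{OpenAI}. Nonpositively curved
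product pieces are joined, through convex collars, by necks in which the dual
metric of the torus is a concave function of the height, and the index form is
estimated with free endpoints over whole passages through a neck. The neck of
\cite{OpenAI} is a small perturbation of a flat one, and the estimate there relies
on this smallness. To reach all manifolds with $\la<0$ we use necks which are far
from flat (section \ref{construction}), and we treat the geodesics which turn back
in them by a Sturm comparison argument (section \ref{passages}). In section
\ref{existence results} we glue these necks to Seifert components, whose metrics
are described by representations as in \cite[section 2.3]{Leeb}. Section
\ref{non-existence} deduces the obstruction from a theorem of Ivanov and
Kapovitch on Busemann functions, and contains the classification and the
examples.

Manifolds are connected but need not be orientable, and metrics are $C^\infty$.
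For Seifert manifolds and their base orbifolds we follow \cite{Scott}.

\section{Metrics on necks}

\subsection{Construction of the neck}
\label{construction}

Let $V$ be a real vector space with a basis $f_1,f_2$, and let $h_1,h_2\in V^*$
satisfy
\begin{equation}
\label{data}
 h_1(f_1)=h_2(f_2)=1,\qquad |h_1(f_2)|<1,\qquad |h_2(f_1)|<1 .
\end{equation}
Later $V$ will cover a decomposing surface, the $f_i$ will be the unit vectors
along the two Seifert fibers, and the kernels of the $h_i$ will be the horizontal
directions on the two sides. In nonpositive curvature both $h_1(f_2)$ and
$h_2(f_1)$ equal the cosine of the angle between the fibers. Here we assume no
relation between these two numbers.

For $p\in V^*$ put
\[ p_i=p(f_i),\qquad \ell_1(p)=p_2-h_1(f_2)\,p_1,\qquad
   \ell_2(p)=p_1-h_2(f_1)\,p_2 . \]
Let $\theta_i\in V^*$ vanish on $f_i$ and take the value 1 on the other basis
vector. Then $p=p_i\,h_i+\ell_i(p)\,\theta_i$ for $i=1,2$.

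We consider metrics $dr^2+g_r$ on $V\times I$, where $I=[r_1,r_2]$ and the $g_r$
are scalar products on $V$. We describe them by the dual quadratic forms $Q_r$ on
$V^*$ and write
\[ w_i(r)=Q_r(\theta_i). \]
A prime denotes the derivative of a function of one variable.

\begin{lem}
\label{path}
There is a smooth path $(Q_r)_{r\in I}$ of positive definite forms with the
following properties.
\begin{enumerate}
\item[(a)] $Q_r''\leq0$.
\item[(b)] Near $r_i$ we have $Q_r=p_i^2+w_i(r)\,\ell_i^2$, that is,
$g_r=h_i^2+w_i(r)^{-1}\theta_i^2$. There the function $w_i$ is affine and
increases strictly towards the interior of $I$.
\item[(c)] For every $p\in V^*$,
\[ \Bigl(\frac{Q_r'(p)}{w_1}\Bigr)'\leq0\ \hbox{ where }Q_r'(p)>0,\qquad
   \Bigl(\frac{Q_r'(p)}{w_2}\Bigr)'\leq0\ \hbox{ where }Q_r'(p)<0 . \]
\item[(d)] A linear automorphism of $V$ which preserves each of the pairs
$(f_1,h_1)$, $(f_2,h_2)$ up to sign preserves every $Q_r$. One which exchanges the
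two pairs up to sign carries $Q_r$ to $Q_{r_1+r_2-r}$.
\end{enumerate}
\end{lem}

\proof
We stay close to the segment between the degenerate forms $p_1^2$ and $p_2^2$ and
bend it sharply near its ends. Put
\[ P_i=p_i^2+\eps\,\ell_i^2,\qquad D=P_2-P_1 . \]
The $P_i$ are positive definite, and $D\to p_2^2-p_1^2$ as $\eps\to0$. By
(\ref{data}) we can fix $\eps>0$ so small that
\[ D(h_1)<0<D(h_2),\qquad D(\theta_2)<0<D(\theta_1). \]
The kernel of $\ell_i$ is spanned by $h_i$. Hence we can fix $\mu>0$ so large that
\[ B_1=\mu\,\ell_1^2-D\qquad\hbox{and}\qquad B_2=\mu\,\ell_2^2+D \]
are positive definite.

Let $S(t)=\frac12\bigl(1+\tanh\frac{t}{1-t^2}\bigr)$ for $|t|<1$, extended smoothly
by 0 for $t\leq-1$ and by 1 for $t\geq1$. It satisfies $S(-t)=1-S(t)$ and
$S'\geq2S(1-S)$. For $0<\delta<\frac12$ the function
$\psi(r)=\int_{-\infty}^rS(t/\delta)\,dt$ is convex, vanishes for $r\leq-\delta$
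and equals $r$ for $r\geq\delta$. On $I=[-2\delta,1+2\delta]$ we define
\[ Q_r=(1-r)P_1+rP_2-\psi(-r)B_1-\psi(r-1)B_2 . \]
As $\delta\to0$ this path approaches the segment from $P_1$ to $P_2$, and its
derivative
\[ Q_r'=D+S\Bigl(\frac{-r}{\delta}\Bigr)B_1-S\Bigl(\frac{r-1}{\delta}\Bigr)B_2 \]
stays bounded. So for small $\delta$ the $Q_r$ are positive definite and
$|w_i'|\leq Cw_i$, with $C$ independent of $\delta$.

Property (a) holds because $\psi$ is convex. For $r\leq-\delta$ we have
$Q_r=p_1^2+(\eps+\mu r)\ell_1^2$, and for $r\geq1+\delta$ we have
$Q_r=p_2^2+(\eps+\mu(1-r))\ell_2^2$. This is (b). The forms $p_i^2$ and $\ell_i^2$
are not affected by changing the sign of a pair $(f_j,h_j)$, and exchanging the
indices 1 and 2 replaces $r$ by $1-r$. This gives (d).

By the same symmetry it suffices to prove the first half of (c), namely
\begin{equation}
\label{condition c}
 Q_r''(p)\leq\frac{w_1'}{w_1}\,Q_r'(p)\qquad\hbox{ if }Q_r'(p)>0 .
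\end{equation}
Where $w_1'\geq0$ this follows from (a). Suppose that $w_1'(r)=Q_r'(\theta_1)<0$.
Then
\[ s:=S\Bigl(\frac{r-1}{\delta}\Bigr)\ >\ s_0:=\frac{D(\theta_1)}{B_2(\theta_1)}\ >\ 0 . \]
In particular $r>1-\delta$, so the term containing $B_1$ vanishes near $r$. Since
$D\leq B_2$, we have $Q_r'=D-sB_2\leq(1-s)B_2$ and therefore
\[ Q_r''\leq-\frac{2s_0}{\delta}(1-s)B_2\leq-\frac{2s_0}{\delta}\,Q_r' . \]
This implies (\ref{condition c}) as soon as $\delta\leq2s_0/C$.
$\Box$

\medskip
We call $V\times I$ with the resulting metric $dr^2+g_r$ a {\em neck}.

\subsection{Geodesics in the neck}
\label{passages}

Let $\si(t)=(x(t),r(t))$ be a unit speed geodesic in a neck. The constant vector
fields $v\in V$ are Killing fields, so the {\em momentum}
$p=g_r(\dot x,\cdot)\in V^*$ is constant. The geodesic equations read
\begin{equation}
\label{geodesic}
 \dot x=Q_r(p,\cdot),\qquad \dot r^2=1-Q_r(p),\qquad
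 \ddot r=-\tfrac12Q_r'(p),
\end{equation}
where $Q_r(\cdot,\cdot)$ is the bilinear form belonging to $Q_r$. We call $\si$
{\em generic} if $\max_{r\in I}Q_r(p)\neq1$. There are two kinds of generic
geodesics.

If the maximum is less than 1, then $|\dot r|$ is bounded away from zero and $\si$
{\em crosses} the neck. If $Q_{r_*}(p)>1$ for some $r_*\in I$, then $r(t)$ stays on
one side of $r_*$, say $r(t)<r_*$. By concavity $Q_r'(p)$ is then bounded below by
a positive constant along $\si$, and so is $-\ddot r$. Hence $\si$ {\em returns} to
the boundary component from which it came. In both cases $\si$ leaves the neck
after finite time in either direction.

For a piecewise smooth vector field $W$ along a geodesic segment $\si$ we write
\[ \Ind(W)=\int\bigl(|\nabla_tW|^2-\langle R(W,\dot\si)\dot\si,W\rangle\bigr)\,dt . \]
The neck may have some positive curvature, but this does not show over a complete
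passage:

\begin{prop}[Positivity of passages]
\label{positivity}
Let $\si:[a,b]\to V\times I$ be a generic geodesic with both endpoints on the
boundary of the neck. Then $\Ind(W)\geq0$ for every vector field $W$ along $\si$,
whatever its values at the endpoints.
\end{prop}

\proof
We use the identity behind the classical index lemma. For Jacobi fields $J,K$ the
quantity $\omega(J,K)=\langle\nabla_tJ,K\rangle-\langle J,\nabla_tK\rangle$ is
constant. Suppose that the Jacobi fields $J_1,J_2,J_3$ are linearly independent at
every point of $\si$ and that $\omega(J_i,J_j)=0$. Writing $W=\sum\phi_iJ_i$ we get
\[ \Ind(W)=\int_a^b\Bigl|\sum\dot\phi_iJ_i\Bigr|^2dt+
   \Bigl[\Bigl\langle\sum\phi_i\nabla_tJ_i,\sum\phi_jJ_j\Bigr\rangle\Bigr]_a^b . \]
It is therefore enough to find such fields for which every linear combination $J$
with constant coefficients satisfies
\begin{equation}
\label{ends}
 \langle\nabla_tJ,J\rangle(a)\leq0\leq\langle\nabla_tJ,J\rangle(b).
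\end{equation}

\medskip\noindent
{\em Crossing geodesics.}
We may assume $\dot r>0$. The fields $\dot\si,f_1,f_2$ are everywhere independent.
The form $\omega$ vanishes on them because $f_1,f_2$ are commuting Killing fields.
For $J=c\,\dot\si+v$ with $v\in V$ we have
\[ \langle\nabla_tJ,J\rangle=\langle\nabla_tv,v\rangle=\tfrac12\,\dot r\,g_r'(v,v). \]
By (b), $g'_{r_1}\leq0\leq g'_{r_2}$, and (\ref{ends}) follows.

\medskip\noindent
{\em Returning geodesics.}
By symmetry we may assume that both endpoints lie at height $r_1$. We write
$f,\theta,w$ for $f_1,\theta_1,w_1$ and parametrise $\si$ on $[-b,b]$, $b>0$. Then
$r(t)$ is even, $\dot r<0$ on $(0,b]$, and $Q_r'(p)>0$ for $r_1\leq r\leq r(0)$.

Since $Q'_{r(0)}(p)\neq0$, the equation $Q_r(p+s\theta)=1$ has a smooth solution
$r=r^s$ for small $s$, with $r^0=r(0)$. Let $\si_s$ be the unit speed geodesic with
momentum $p+s\theta$ and $\si_s(0)=(x(0),r^s)$. (To define it on all of $[-b,b]$,
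extend the neck slightly by the formula in (b).) Let $Y=(\xi,\eta)$ be the Jacobi
field of this variation, with $\xi(t)\in V$ and $\eta(t)\in\R$. All $\si_s$ turn at
time 0, so $\eta$ is even and $\xi$ is odd.

We use the fields $\dot\si,f,Y$. As before $\omega(f,\dot\si)=0$. The $\si_s$ have
unit speed, so $\nabla_tY\perp\dot\si$ and $\omega(Y,\dot\si)=0$. Near the endpoints
$f$ is parallel by (b), and $\langle\dot\si_s,f\rangle=p_1$ does not depend on $s$.
Hence $\nabla_tY\perp f$ near the endpoints, and $\omega(Y,f)=0$.

Put $u=\theta(\dot x)=Q_r(p,\theta)$. The three fields are independent exactly
where the even function
\[ n=\dot r\,\theta(\xi)-u\,\eta \]
does not vanish. We claim that
\begin{equation}
\label{claim}
 n>0\quad\hbox{ and }\quad\dot n\geq0\qquad\hbox{ on }[0,b].
\end{equation}

Differentiating the first two equations of (\ref{geodesic}) with respect to $s$
gives
\[ \theta(\dot\xi)=Q_r'(p,\theta)\,\eta+w,\qquad \dot r\dot\eta-\ddot r\eta=-u . \]
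Together with $\dot u=Q_r'(p,\theta)\,\dot r$ this yields
$\dot n=\ddot r\,\theta(\xi)+w\dot r-u\dot\eta$ and then
\begin{equation}
\label{wronskian}
 \dot r\,\dot n-\ddot r\,n=N,\qquad\hbox{ where }N=u^2+w\,\dot r^2 .
\end{equation}
To express $N$ as a function of $r$, let
\[ m(r)=\frac1{g_r(f,f)}=\min\{Q_r(\zeta):\zeta\in V^*,\ \zeta(f)=1\}. \]
Then $Q_r(p)-u^2/w=\min_sQ_r(p+s\theta)=p_1^2\,m(r)$, and so
\[ N=w(r)\bigl(1-p_1^2\,m(r)\bigr). \]
The function $m$ is a minimum of concave functions and equals 1 near $r_1$. It is
therefore concave and nonincreasing. Moreover $p_1^2\leq Q_{r_1}(p)<1$, because
$\dot r(b)\neq0$. Thus $1-p_1^2m$ is positive and nondecreasing. With (c) we
conclude that
\[ q(r):=\frac{Q_r'(p)}{2N}=\frac{Q_r'(p)}{w}\cdot\frac1{2(1-p_1^2m)} \]
is positive and nonincreasing on $[r_1,r(0)]$.

Since $\ddot r=-qN$, equation (\ref{wronskian}) says
$\dot r\,\dot n/N+q\,n=1$. We differentiate this and cancel $\dot r$, which vanishes
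only at $t=0$. The result is
\[ \frac{d}{dt}\Bigl(\frac{\dot n}{N}\Bigr)=-q'(r)\,n,\qquad
   n(0)=\frac1{q(r(0))}>0,\qquad \dot n(0)=0 . \]
As $-q'\geq0$, the function $\dot n/N$ is nondecreasing as long as $n$ is positive.
This proves (\ref{claim}). In particular $\dot\si,f,Y$ are everywhere independent.

It remains to check (\ref{ends}). Near the endpoints the neck is the Riemannian
product of a surface with metric $dr^2+w^{-1}\theta^2$ and a line in direction $f$.
The unit normal $\nu$ to $\dot\si$ and $f$ is parallel along $\si$ there, and
$\nabla_tY$ is a multiple of $\nu$. With $y=\langle Y,\nu\rangle$ we obtain for
$J=c_1\dot\si+c_2f+c_3Y$ that
\[ \langle\nabla_tJ,J\rangle=c_3^2\,y\,\dot y . \]
The projections of $\dot\si$ and $Y$ to the surface span a parallelogram of area
$n/\sqrt w$, and the first of them has length $\sqrt{1-p_1^2}$. Hence
\[ y^2=\frac{n^2}{(1-p_1^2)\,w} . \]
Near $t=b$ the function $n$ is nondecreasing by (\ref{claim}), and $w(r(t))$ is
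decreasing by (b). So $y\dot y\geq0$ at $b$. Since $y^2$ is even, $y\dot y\leq0$ at
$-b$.
$\Box$

\medskip
For $L>0$ the map $(x,r)\mapsto(x/L,r)$ is a homothety from the {\em stretched}
neck $(V\times I,\,L^2dr^2+g_r)$ to the original one. So the results of this
section apply to stretched necks too.

\section{Existence results}
\label{existence results}

\subsection{Gluing necks to Seifert components}

From now on a {\em graph-manifold} is a closed non-geometric Haken manifold $M$
whose canonical decomposition has only Seifert components. We replace components
which are twisted interval bundles by their one-sided core surfaces. Then $M$ is cut
along finitely many tori and Klein bottles, possibly one-sided, into Seifert
manifolds with hyperbolic base orbifolds.

The lifts of the decomposing surfaces, called {\em walls}, divide the universal
cover into {\em blocks}. Let $\Ga_v\subset\pi_1(M)$ be the stabiliser of a block $v$.
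It has an infinite cyclic normal subgroup generated by the generic fiber $f_v$. The
stabiliser $\Ga_E$ of the wall $E$ between two blocks $v$ and $w$ is a torus or
Klein bottle group, and $f_v,f_w$ are linearly independent elements of its
translation lattice.

Suppose that for each Seifert component $X$ we are given a representation
$\pi_1(X)\to\Isom(\R)$ under which the generic fiber acts as a non-trivial
translation. We obtain representations $\phi_v:\Ga_v\to\Isom(\R)$ for all blocks,
well-defined up to conjugation. Let $\tau_v(\ga)$ denote the minimal displacement of
$\phi_v(\ga)$.

\begin{dfn}
Such a family of representations is a {\bf translation system} if
$\tau_v(f_w)\leq\tau_w(f_w)$ for all adjacent blocks $v,w$. It is {\bf strict} if all
these inequalities are strict.
\end{dfn}

\begin{prop}
\label{gluing}
A graph-manifold $M$ with a strict translation system admits a metric without
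conjugate points. Outside regular neighbourhoods of the decomposing surfaces, the
metric is nonpositively curved and locally a product.
\end{prop}

\proof
{\em The necks.}
For each decomposing surface choose a wall $E$ above it, with adjacent blocks $v$
and $w$. Let $\Lambda\subset\Ga_E$ be the lattice of translations which preserve
the sides of $E$, and let $V=\Lambda\otimes\R$. The group $\Ga_E$ acts on $V$
freely and cocompactly by affine maps, whose linear parts are given by conjugation.
Since $\Lambda$ commutes with $f_v$ and $f_w$, it acts by translations under
$\phi_v$ and $\phi_w$. This defines linear forms $h_1,h_2\in V^*$. Put
\[ f_1=f_v/h_1(f_v),\qquad f_2=f_w/h_2(f_w). \]
Strictness is precisely condition (\ref{data}), so Lemma \ref{path} provides a neck
$V\times I$. An element of $\Ga_E$ preserves the pairs $(f_i,h_i)$ up to sign if it
preserves the sides of $E$, and exchanges them up to sign otherwise. In the second
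case we let it act on $I$ by reflection. By (d), $\Ga_E$ then acts isometrically on
the neck. We stretch all necks by a factor $L$ to be chosen below.

\medskip\noindent
{\em The Seifert components.}
For each component choose a block $v$ above it and a complete hyperbolic metric of
finite area on the interior of the base orbifold. Together with $\phi_v$ this gives
a free and properly discontinuous isometric action of $\Ga_v$ on $\H^2\times\R$.
Choose an invariant family of disjoint horoballs in $\H^2$, one for each wall $E$ of
$v$.

The group $\Ga_E\cap\Ga_v$ acts cocompactly on the product of the corresponding
horocycle with $\R$. By Bieberbach's theorem there is an equivariant affine
identification of this plane with $V$. Under it the $\R$-coordinate has differential
$h_1$. The differential of arc length on the horocycle vanishes on $f_1$, so it
equals $\pm\kappa\theta_1$ for some $\kappa>0$. After scaling the hyperbolic metric
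by $R^2$, the metric over the horoball becomes
\begin{equation}
\label{collar}
 dt^2+\rho(t)^2\theta_1^2+h_1^2,\qquad t\geq0,
\end{equation}
with $\rho(t)=R\kappa e^{-t/R}$. This function has value $R\kappa$ and slope
$-\kappa$ at $t=0$.

By (b), the adjacent end of the stretched neck also has the form (\ref{collar}). If
we place this end at $t=t_0$, its warping function is
$w_1(r_1+(t-t_0)/L)^{-1/2}$. This function is strictly convex. Its value $\rho_0$ at
$t_0$ does not depend on $L$, and its slope there is negative and tends to 0 as
$L\to\infty$. Choose $R$ and $L$ so large that, for each of the finitely many ends,
$R\kappa>\rho_0$ and this slope is greater than $-\kappa$. For each end choose
$t_0>0$ so that $(\rho_0-R\kappa)/t_0$ lies strictly between the two slopes. Then the
two germs are joined by a smooth, convex, decreasing function $\rho$ on $[0,t_0]$.

We replace the part of $\H^2\times\R$ over each horoball by $V\times[0,t_0]$ with
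the metric (\ref{collar}) for this $\rho$. This can be done
$\Ga_v$-equivariantly, and the curvature stays nonpositive. The quotients of the
modified blocks and of the necks fit together to a closed smooth Riemannian manifold
$M'$. It has the same graph of groups as $M$, hence the same fundamental group.

\medskip\noindent
{\em Absence of conjugate points.}
In a neck, the momenta of non-generic geodesics form the unit circle of a norm on
$V^*$. So the unit vectors over the open necks which are tangent to non-generic
geodesics form a null set. A complete geodesic of $M'$ which meets this set does so
during an open time interval, in particular at a rational time. Consequently, for
almost every initial vector, all visits of the geodesic to the open necks are
generic.

Let $\si:\R\to M'$ be such a geodesic and $W$ a compactly supported field along it.
The times at which $\si$ lies in the open necks form a countable union of disjoint
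bounded open intervals. Each of them contributes a nonnegative amount to $\Ind(W)$ by
Proposition \ref{positivity}. At all other times the curvature is nonpositive and the
integrand is nonnegative. Thus $\Ind(W)\geq0$.

If some geodesic of $M'$ had conjugate points, it would carry a compactly supported
field of negative index. The same would then hold for all geodesics with nearby
initial vectors, which we have just excluded. So $M'$ has no conjugate points.

In particular $M'$ is covered by $\R^3$. Thus $M$ and $M'$ are closed
$P^2$-irreducible Haken manifolds with isomorphic fundamental groups. By the theorem
of Waldhausen \cite{Waldhausen}, and Heil \cite{Heil} in the non-orientable case,
they are diffeomorphic.
$\Box$

\subsection{The numerical criterion}

A {\em product cover} of $M$ is an orientable finite regular cover $\hat M$ in which
all decomposing surfaces are two-sided tori and all components $X_v$ are products of
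an orientable surface and a circle. Product covers always exist, see \cite{KL}. From
here on $v$ indexes the components of $\hat M$, and $f_v$ is the fiber of $X_v$.

Orient $\hat M$ and the fibers. For a boundary torus $T$ of $X_v$ let
$f_T\in H_1(T)$ be the fiber of the component $X_{w(T)}$ on the other side. Let
$b_T=f_T\cdot f_v\neq0$ be the intersection number for the boundary orientation of
$T$. It is the same when computed from the other side. The boundary curves $z_T$ of a
section of $X_v$, oriented so that $z_T\cdot f_v=1$, have sum zero in $H_1(X_v)$.
Write $f_T=b_Tz_T+c_Tf_v$. The {\em charge} of $X_v$ is $k_v=\sum_Tc_T/b_T$, and
\begin{equation}
\label{relation}
 \sum_{T\subset\D X_v}\frac{f_T}{b_T}=k_vf_v\qquad\hbox{ in }H_1(X_v,\R).
\end{equation}
Up to a factor this is the only linear relation between $f_v$ and the $f_T$. The
charges do not depend on the orientations of the fibers. Reversing the orientation of
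$\hat M$ changes the signs of all $k_v$ and all $b_T$.

The matrix $A$ in (\ref{matrix}) is symmetric and irreducible, and its off-diagonal
entries are nonpositive. By the Perron--Frobenius theorem its least eigenvalue $\la$
is simple and has a positive eigenvector. The next lemma is an equivariant form of
linear algebra which appears in \cite[section 3]{Neumann} and \cite{BS}.

\begin{lem}
\label{eigenvalue}
$M$ has a translation system if and only if $\la\leq0$, and a strict one if and only
if $\la<0$. In particular the sign of $\la$ does not depend on the product cover.
\end{lem}

\proof
A translation system restricts to homomorphisms $h_v:H_1(X_v)\to\R$, because $f_v$
is central in $\pi_1(X_v)$. Put $a_v=|h_v(f_v)|>0$. Then
$|h_v(f_T)|\leq a_{w(T)}$, and applying $h_v$ to (\ref{relation}) gives
$(Aa)_v\leq0$. Hence $\la\leq0$. For a strict system all these inequalities are
strict.

Conversely let $\la\leq0$, and let $a$ be a positive eigenvector for $\la$. The deck
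group $G$ of $\hat M$ preserves $A$ and hence $a$. We have
\[ (|k_v|-\la)\,a_v=\sum_{T\subset\D X_v}\frac{a_{w(T)}}{|b_T|}>0 . \]
So $t_v=|k_v|/(|k_v|-\la)$ lies in $[0,1]$, and $t_v<1$ if $\la<0$. The values
\begin{equation}
\label{values}
 h_v(f_v)=a_v,\qquad h_v(f_T)=\sgn(k_vb_T)\,t_v\,a_{w(T)}
\end{equation}
are compatible with (\ref{relation}). Hence the classes $h_v\in H^1(X_v,\R)$ which
satisfy (\ref{values}) form a non-empty affine space.

Let $G_v\subset G$ be the stabiliser of $X_v$, and let $\chi:G_v\to\{\pm1\}$ describe
its action on $f_v$. The class $\sgn(k_vb_T)f_T$ does not depend on the orientations
of $\hat M$ and $f_T$, and it changes sign with $f_v$. So our affine space is
invariant under the action $h\mapsto\chi(g)\,g^*h$ of the finite group $G_v$, and we
can choose $h_v$ to be a fixed point. For the component $X=X_v/G_v$ of $M$,
restriction is an isomorphism
\[ H^1(\pi_1(X),\R_\chi)\cong H^1(\pi_1(X_v),\R_\chi)^{G_v}. \]
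Thus $h_v$ extends to a cocycle $c$ on $\pi_1(X)$, and $\ga\in\pi_1(X)$ acts on $\R$
by $x\mapsto\chi(\ga)x+c(\ga)$. We do this for one $v$ in each $G$-orbit. By
(\ref{values}) and the invariance of $a$, the result is a translation system, and it
is strict if $\la<0$.
$\Box$

\medskip
If $k_v=0$ for some $v$, then the positive eigenvector satisfies
$\la a_v=(Aa)_v<0$. So Proposition \ref{gluing} and Lemma \ref{eigenvalue} give:

\begin{thm}[Existence]
\label{existence}
A closed graph-manifold with $\la<0$ admits a smooth Riemannian metric without
conjugate points. This applies in particular if at least one Seifert component of a
product cover has charge zero.
\end{thm}

\section{Non-existence and classification}
\label{non-existence}

\subsection{The obstruction}

Let $\Ga$ be the deck group of the universal cover of a closed manifold without
conjugate points, and put $\|\ga\|=\min_xd(x,\ga x)$. We need two known facts.
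\begin{enumerate}
\item Every $\ga\neq1$ has an axis, and it translates all its axes by $\|\ga\|>0$
(Croke and Schroeder \cite{CS}; see \cite[Lemma 2.1]{IK}).
\item The Busemann functions $\beta_c(x)=\lim_{t\to\infty}(d(x,c(t))-t)$ of any two
axes of $\ga$, oriented in the direction of translation, differ by a constant
\cite[Proposition 3.1]{IK}.
\end{enumerate}
As in \cite[section 4]{IK} it follows that, for an axis $c$ of $\ga$,
\[ h_\ga(\alpha)=\beta_c(x)-\beta_c(\alpha x) \]
is independent of $x$ and defines a homomorphism from the centraliser $Z(\ga)$ to
$\R$, with $h_\ga(\ga)=\|\ga\|$. Busemann functions are 1-Lipschitz, so
\begin{equation}
\label{lipschitz}
 |h_\ga(\alpha)|\leq\|\alpha\| .
\end{equation}
Equality here is a symmetric relation:

\begin{lem}
\label{equality}
Let $\alpha,\ga\neq1$ commute and let $\eps=\pm1$. If $h_\ga(\alpha)=\eps\|\alpha\|$,
then $h_\alpha(\ga)=\eps\|\ga\|$.
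\end{lem}

\proof
Let $c$ be an axis of $\ga$ and $\bar c$ an axis of $\alpha$. The 1-Lipschitz
function $F=\eps\beta_c$ satisfies $F(\alpha x)=F(x)-\|\alpha\|$, so it decreases at
unit rate along $\bar c$. Thus $F(x)\leq d(x,\bar c(t))-t+F(\bar c(0))$ for all $t$,
and $F-\beta_{\bar c}$ is bounded above. Evaluating at the points $\ga^jx$ shows that
$j\,(h_\alpha(\ga)-\eps\|\ga\|)$ is bounded above for $j\in\Z$.
$\Box$

\begin{dfn}
A graph-manifold is {\bf exceptional} if it has a product cover for which $\la=0$
and all charges have the same sign.
\end{dfn}

\begin{thm}[Obstruction]
\label{obstruction}
If a closed graph-manifold admits a smooth metric without conjugate points, then in
every product cover either $\la<0$, or $\la=0$ and all charges have the same sign.
\end{thm}

\proof
Lift the metric to the cover. Put $a_v=\|f_v\|$, and let $h_v$ be the restriction of
$h_{f_v}$ to $\pi_1(X_v)$. By (\ref{relation}) and (\ref{lipschitz}),
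\[ k_va_v=\sum_{T\subset\D X_v}\frac{h_v(f_T)}{b_T},\qquad |h_v(f_T)|\leq a_{w(T)} . \]
Hence $(Aa)_v\leq0$ for all $v$, and $\la\leq0$.

Suppose that $\la=0$. Then $\langle Aa,a\rangle\geq0$, which forces $Aa=0$. So all
charges are non-zero and equality holds in every term:
\[ h_v(f_T)=\sgn(k_vb_T)\,a_{w(T)} . \]
Let $w=w(T)$. Seen from $X_w$, the same formula reads
$h_w(f_v)=\sgn(k_wb_T)\,a_v$. Lemma \ref{equality}, applied to the two fibers in
$\pi_1(T)$, gives $\sgn k_v=\sgn k_w$. The dual graph is connected, so all charges
have the same sign.
$\Box$

\medskip
The manifolds which remain undecided are of a very special kind. The following
description is a standard consequence of the theory of fibered graph-manifolds,
compare \cite{BS}.

\begin{lem}
\label{exceptional}
An exceptional graph-manifold is finitely covered by the mapping torus of a
non-trivial product of Dehn twists, all in the same direction, along disjoint
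essential curves in a closed orientable surface of genus $\geq2$.
\end{lem}

\proof
Orient the product cover so that all $k_v>0$, and take a positive rational vector $a$
with $Aa=0$. The signs of the $b_T$ define a mod 2 cohomology class of the dual graph.
After passing to a cover of degree at most 2 which kills this class, we can orient
the fibers so that all $b_T>0$.

By (\ref{relation}) there are rational classes $h_v$ with $h_v(f_v)=a_v$ and
$h_v(f_T)=a_{w(T)}$, and they agree on the decomposing tori. Represent them by closed
1-forms which are positive on the fibers and linear near the boundary. These fit
together to a nowhere vanishing closed form with rational periods. After rescaling, it
defines a fibration over the circle with connected fiber, in which $f_v$ has degree
$a_v\in\Z$.

Let $d$ be a positive common multiple of the $a_v$. Flowing along the Seifert fibers
shows that the $d$-th power of the monodromy is a product of Dehn twists along the
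curves in which the fiber meets the tori. The twisting at $T$ is given by the class
$d\,(f_T/a_{w(T)}-f_v/a_v)$. Its intersection number with $f_v$ is $d\,b_T/a_{w(T)}$,
which is always positive.
$\Box$

\subsection{Closed 3-manifolds in general}

By a {\em surface subgroup} we mean a subgroup isomorphic to the fundamental group of
a closed orientable surface of genus $\geq2$. Its existence is not affected by passing
to finite covers.

\begin{thm}[Classification]
\label{classification}
Let $M$ be a closed 3-manifold which is not an exceptional graph-manifold. Then $M$
admits a metric without conjugate points if and only if $M$ admits a flat metric, or
$M$ is aspherical and $\pi_1(M)$ has a surface subgroup.
\end{thm}

\proof
Both conditions imply that $M$ is aspherical. We go through the cases allowed by the
Geometrisation Theorem. Flat manifolds need no discussion.

Manifolds modelled on $\H^2\times\R$ or $\H^3$ are nonpositively curved and have
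surface subgroups, the latter by Kahn and Markovic \cite{KM}. A non-geometric manifold
with a hyperbolic component is nonpositively curved by \cite[Theorem 3.3]{Leeb}, and
the fundamental group of this cusped component has a surface subgroup by Cooper, Long
and Reid \cite{CLR}.

A manifold modelled on $Nil$ or $\widetilde{SL(2,\R)}$ is finitely covered by a circle
bundle whose fiber $f$ is central and has finite order in homology. Since
$h_f(f)>0$ is then impossible, there is no metric without conjugate points \cite{IK}.
A $Sol$-manifold is finitely covered by a torus bundle with monodromy
$\Phi\in SL(2,\Z)$ of trace $t>2$. For $0\neq\ga\in\Z^2$ we have
$t\ga=\Phi\ga+\Phi^{-1}\ga$, and $\Phi^{\pm1}\ga$ are conjugate to $\ga$. So
(\ref{lipschitz}) would give $t\|\ga\|\leq2\|\ga\|$, and again there is no such
metric. None of these manifolds has a surface subgroup. For $Nil$ and $Sol$ the group
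is virtually solvable. For $\widetilde{SL(2,\R)}$ a surface subgroup would map
isomorphically onto a finite index subgroup of the base group and force the Euler
number to vanish.

Finally let $M$ be a graph-manifold. Choose a product cover in which no component is
adjacent to itself. Neumann \cite[Theorem 2.1]{Neumann}, whose matrix $A_-$ is our
$-A$, proved that there is a surface subgroup if and only if either $\la<0$, or
$\la=0$ and all charges have the same sign. The second alternative is excluded by
hypothesis, so the claim follows from Theorems \ref{existence} and \ref{obstruction}.
$\Box$

\subsection{Examples}

The manifolds in this section are their own product covers. First let $M$ be glued
from two products $X_0,X_1$ with one boundary torus each. Let $z_0,z_1$ be the boundary
curves of their base surfaces, and write $f_1=bz_0+c_0f_0$ and $f_0=bz_1+c_1f_1$ with
$b\neq0$. Then $k_i=c_i/b$ and
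\[ A=\frac1{|b|}\begin{pmatrix}|c_0|&-1\\-1&|c_1|\end{pmatrix}. \]
According to \cite[Example 4.1]{Leeb}, a metric of nonpositive curvature exists only if
$c_0=c_1=0$. Theorems \ref{existence} and \ref{obstruction} give:

\begin{ex}
The manifold $M$ admits a metric without conjugate points if $c_0c_1=0$, and it admits
none if $c_0c_1\notin\{0,1\}$. It is exceptional if $c_0c_1=1$.
\end{ex}

Next take disjoint, essential, pairwise non-isotopic curves in a closed orientable
surface of genus $\geq2$, and perform $n_j\neq0$ Dehn twists along the $j$-th curve.
For a suitable orientation of the mapping torus, the torus over this curve has
$b_T=n_j$ and $c_T=1$. So the vector $a=(1,\dots,1)$ satisfies
\[ (Aa)_v=\Bigl|\sum_{T\subset\D X_v}\frac1{b_T}\Bigr|
   -\sum_{T\subset\D X_v}\frac1{|b_T|}\leq0, \]
with equality for all $v$ exactly if all $n_j$ have the same sign.

\begin{ex}
\label{twists}
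The mapping torus of such a multitwist admits a metric without conjugate points if
twists of both directions occur. Otherwise it is exceptional.
\end{ex}

Finally we consider the linear chains $X_0,\dots,X_{n+1}$ of
\cite[section 4.1]{Leeb}. There the homology groups of all decomposing tori are
identified with $\Z^2$. The manifold is determined by the fibers $f_0,\dots,f_{n+1}$
and by the null-homologous boundary curves of the two end components, which we denote
by $z_0$ and $z_{n+1}$.

\begin{ex}
\label{chains}
(i) Leeb's manifolds, given by $f_i=f_0+iz_0$ and $z_{n+1}=f_0+(n+2)z_0$, admit no
metric without conjugate points.

\noindent
(ii) The manifolds given by $f_i=z_0+(i-1)f_0$ for $i\geq1$ and
$z_{n+1}=z_0+(n+1)f_0$ admit a metric without conjugate points, but none of
nonpositive curvature.
\end{ex}

\proof
(i) All $|b_T|$ equal 1. In homology we have $f_1=f_0$ in $X_0$, then
$f_{i-1}+f_{i+1}=2f_i$ in $X_i$ for $1\leq i\leq n$, and $f_n=2f_{n+1}$ in $X_{n+1}$.
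By (\ref{relation}), $|k_0|=1$ and $|k_i|=2$ for $i\geq1$. Therefore
\[ \langle Aa,a\rangle=\sum_{i=0}^n(a_i-a_{i+1})^2+a_{n+1}^2 \]
is positive definite, and Theorem \ref{obstruction} applies.

(ii) Since $f_1=z_0$, we have $k_0=0$, and Theorem \ref{existence} applies. For the
second assertion we use the criterion of \cite[section 4.1]{Leeb}. Identify the
projective line over $\Z^2\otimes\R$ with the boundary of the upper half plane so that
$[f_0]=\infty$ and $[z_0+jf_0]=j$. Let $C_0$ be the geodesic from $[z_0]$ to $[f_0]$,
and let $C_i$ be the union of the geodesics which end at $[f_i]=i-1$ and meet
$C_{i-1}$. A metric of nonpositive curvature exists if and only if $C_n$ meets the
geodesic from $[f_{n+1}]=n$ to $[z_{n+1}]=n+1$. By induction, all points of $C_i$ have
real part at most $\max(0,i-1)$, so this does not happen.
$\Box$

\medskip
For $n=0$ and base surfaces of genus one, the manifold in (ii) is the example of
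\cite{OpenAI}.

\end{document}
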